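\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calT}{{\mathcal T}}
\newcommand{\calW}{{\mathcal W}}
\newcommand{\gotJ}{{\mathfrak J}}
\newcommand{\ol}{\overline}
\newcommand{\ul}{\underline}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\GL}{\operatorname{GL}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
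\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem*{question*}{Question}

\title[$L^2$-Betti numbers and residually finite groups]{$L^2$-Betti numbers arising from finitely presented residually finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\pagestyle{plain}

\begin{abstract}
We solve the Atiyah problem for closed manifolds with residually finite fundamental group: their $\ell^2$-Betti numbers are exactly the non-negative computable real numbers. Equivalently, these are the growth rates of Betti numbers in residual towers of finite covers. We also determine the second $\ell^2$-Betti numbers of finitely presented groups. They are the non-negative upper limits of computable sequences of rationals, and in the residually finite case the non-negative infima of such sequences. The main tool is a residually finite version of Higman's embedding theorem: a finitely generated group embeds in a finitely presented residually finite group if and only if it is recursively presented and effectively residually finite.
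\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and the Atiyah problem}\label{section-introduction}

The $\ell^2$-Betti numbers first appeared in Atiyah's work \cite{Ati} on elliptic operators on infinite coverings. For a closed manifold $M$, the number $b_p^{(2)}(\wt M)$ is the von Neumann dimension of the space of square-integrable harmonic $p$-forms on the universal cover. Atiyah asked whether it can be irrational. We now know that it can, and his question has turned into the following one.

\begin{question*}[The Atiyah problem]
Which real numbers are $\ell^2$-Betti numbers of closed manifolds?
\end{question*}

The problem is algebraic. For a group $G$, let $\calC(G,\Q)$ be the set of von Neumann dimensions of kernels of matrices over $\Q G$. The numbers in question are the elements of the sets $\calC(G,\Q)$ with $G$ finitely presented, and in this form the problem heads Grabowski's list in \cite[Section 1]{Gra14}. The case of residually finite $G$ has a special interest. By L\"uck's approximation theorem \cite{Luck94}, the $\ell^2$-Betti numbers are then the growth rates of ordinary Betti numbers in towers of finite covers.

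Much of what is known goes back to the lamplighter group $\Gamma=\Z_2\wr\Z$ and to the spectral computations of Grigorchuk and \.Zuk \cite{GZ} and of Dicks and Schick \cite{DiSc}. Austin \cite{Aus} proved that irrational values arise from finitely generated groups. Grabowski \cite{Gra14} and Pichot, Schick and \.Zuk \cite{PSZ} showed that every non-negative real number arises from a finitely generated group, and every non-negative computable number from a finitely presented one. The passage to finitely presented groups uses Higman's embedding theorem, which does not preserve residual finiteness. For finitely presented residually finite groups, particular families of values have been found. Since $\Gamma$ embeds in a finitely presented metabelian group, these include the transcendental numbers of Grabowski \cite{Gra16} and the lacunary series of Ara and Claramunt \cite{AC}. Our first result gives the whole set.

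\begin{theorem}[Theorem \ref{theorem-manifolds}]\label{theorem-A}
For a real number $r\geq 0$, the following are equivalent:
\begin{enumerate}[a),leftmargin=1cm]
\item $r$ is computable;
\item $r\in\calC(G,\Q)$ for some finitely presented residually finite group $G$;
\item $r=b_p^{(2)}(\wt M)$ for some $p$ and some closed manifold $M$ with residually finite fundamental group;
\item $r=\lim_i b_p(\wt M/G_i;\Q)/[G:G_i]$ for some $p$, some closed manifold $M$, and some descending chain of finite-index normal subgroups $G_i$ of $G=\pi_1(M)$ with trivial intersection.
\end{enumerate}
One can always take $p=3$, and $M$ of any prescribed dimension $d\geq 7$.
\end{theorem}

The computability of these numbers was known \cite{Gra14,LU}. What is new is that all computable numbers occur.

The same list in \cite{Gra14} asks about the values of the $\ell^2$-Betti numbers \emph{of} a group, that is, of its classifying space. For finitely generated groups, Fournier-Facio and Sun \cite{FFS} showed that these can be prescribed. For finitely presented groups we obtain a complete answer in degree two, with or without residual finiteness.

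\begin{theorem}[Theorem \ref{theorem-groups}]\label{theorem-B}
Let $r\geq 0$ be a real number.
\begin{enumerate}[i),leftmargin=1cm]
\item $r=b_2^{(2)}(G)$ for some finitely presented group $G$ if and only if $r$ is the upper limit of a computable sequence of rational numbers.
\item $r=b_2^{(2)}(G)$ for some finitely presented residually finite group $G$ if and only if $r$ is the infimum of a computable sequence of rational numbers.
\end{enumerate}
\end{theorem}

In particular, the second $\ell^2$-Betti number of a finitely presented residually finite group need not be computable.

The residually finite statements rest on a new embedding theorem. Higman \cite{Hig} proved that the finitely generated subgroups of finitely presented groups are the recursively presented ones. Kharlampovich, Myasnikov and Sapir \cite{KMS} constructed finitely presented residually finite groups with arbitrarily hard word problem, which raises the question of a residually finite form of Higman's theorem. Rauzy \cite{Rau} showed that a solvable word problem is not enough. A subgroup of a finitely presented residually finite group is also \emph{effectively residually finite}: some algorithm lists finite quotients of it which separate its elements. We prove that there is no further obstruction.

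\begin{theorem}[Theorem \ref{theorem-embedding}]\label{theorem-C}
A finitely generated group embeds in a finitely presented residually finite group if and only if it is recursively presented and effectively residually finite. The image can be taken to be closed in the profinite topology.
\end{theorem}

The theorem applies, for instance, to all finitely generated linear groups, and to all groups generated by finite automata, such as Grigorchuk's group.

Several ingredients are borrowed. The encoding of a counter by two letters comes from the work of Kharlampovich and Sapir on Minsky machines, see \cite{KMS}, and the last step of the embedding is Higman's rope trick. Our computations over the lamplighter group use the towers of \cite{AC} and the method of \cite{Gra14,Gra16}. Relators which are large powers were used to control first $\ell^2$-Betti numbers by Osin and Thom \cite{OT}. The main new idea is to write a vector as
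$$v=x_1+\cdots+x_{k-1}+v_k\qquad\text{for every }k.$$
Here each $x_i$ lies in a finite representation of the group, and the tail $v_k$ is forced to satisfy the $k$-th defining relation. The vector $v$ then satisfies all the relations, while the quotients in which a tail is zero witness residual finiteness.

The paper is arranged in the following way. Section \ref{section-preliminaries} collects background on $\ell^2$-Betti numbers, computable numbers and profinite topologies. Section \ref{section-embedding} contains the proof of the embedding theorem. In Section \ref{section-lamplighter} we combine it with a computation over the lamplighter group to obtain Theorem \ref{theorem-A}. Section \ref{section-groups} is devoted to Theorem \ref{theorem-B}, and ends with the cases of the Atiyah problem that we do not settle.

\section{Preliminaries}\label{section-preliminaries}

\subsection{\texorpdfstring{$\ell^2$}{l2}-Betti numbers}

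Let $G$ be a countable group. A matrix $B$ over $\Q G$ with $n$ columns acts on $\ell^2(G)^n$, and we put $b^{(2)}(B)=\dim_{\calN(G)}\ker B$. The set $\calC(G,\Q)$ of these numbers is closed under addition, and it can only grow when $G$ is replaced by a larger group. Passing to a multiple of $B^*B$, we can write each of its elements as $b^{(2)}(\Delta)$ with $\Delta\in M_n(\Z G)$ positive. If $K\geq 2$ is an integer with $\|\Delta\|\leq K$, the spectral theorem gives
\begin{equation}\label{equation-infimum}
b^{(2)}(\Delta)=\inf_{m\geq 1}\Tr\big((1-\Delta/K)^m\big).
\end{equation}
Here $\Tr$ is the sum of the coefficients of the identity element in the diagonal entries.

The $\ell^2$-Betti numbers of $G$ are $b_p^{(2)}(G)=\dim_{\calN(G)}\Tor_p^{\C G}(\calN(G),\C)$. We use the following facts from \cite[Chapters 6 and 7]{Luck}. The dimension is additive, continuous along directed unions, and preserved by induction from subgroups. All the $b_p^{(2)}$ vanish for infinite amenable groups and for groups of the form $A\times\Z$. They are multiplied by the index on passing to a subgroup of finite index, and $b_2^{(2)}$ is additive for free products.

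The next lemma is standard, cf.\ \cite[Lemma 10.5]{Luck} and \cite{PSZ}.

\begin{lemma}\label{lemma-manifold}
Let $G$ be finitely presented. The $\ell^2$-Betti numbers of a closed manifold with fundamental group $G$ belong to $\calC(G,\Q)$. Conversely, for $r\in\calC(G,\Q)$ and $d\geq 7$ there is a closed smooth $d$-manifold $M$ with $\pi_1(M)=G$ and $b_3^{(2)}(\wt M)=r$.
\end{lemma}

\begin{proof}
For the first statement, use the combinatorial Laplacians. For the second, let $r=b^{(2)}(\Delta)$ with $\Delta\in M_n(\Z G)$. Wedge $n$ two-spheres to a presentation complex of $G$, and attach $n$ three-cells along the elements of $\pi_2$ given by $\Delta$. The resulting complex has third $\ell^2$-Betti number $r$. Embed a homotopy equivalent $3$-dimensional polyhedron in $\R^{d+1}$, and let $M$ be the boundary of a smooth regular neighborhood. The inclusion of $M$ in the neighborhood is $(d-3)$-connected. It therefore preserves $\pi_1$ and $b_3^{(2)}$.
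\end{proof}

\subsection{Computable real numbers}

\begin{definition}
A real number $r$ is \emph{computable} if there is a computable sequence $(q_n)$ of rationals with $|r-q_n|\leq 2^{-n}$. It is \emph{upper semicomputable} if $r=\inf_n q_n$ for a computable sequence of rationals, and \emph{limsup-computable} if $r=\limsup_n q_n$ for such a sequence.
\end{definition}

These three classes form a strictly increasing chain \cite{ZW}. Each is closed under adding a rational and under multiplying by a positive rational. A computable number has a computable binary expansion.

\begin{lemma}[cf.\ \cite{ZW}]\label{lemma-limsup}
Let $(q_{i,n})_{i,n\geq 0}$ be a computable family of non-negative rationals. Suppose that, for each $i$, we have $q_{i,n}=q_i$ for all large $n$. Then $\inf_i q_i$ is limsup-computable.
\end{lemma}

\begin{proof}
Let $i(n)$ be the least $i<n$ with $q_{i,n}\neq q_{i,n-1}$, and let $i(n)=n$ if there is none. Then $i(n)\to\infty$. For large $n$ put $p_n=\min_{i<i(n)}q_{i,n}$. Clearly $\limsup p_n\leq q_i$ for each $i$. There are infinitely many $n$ such that $i(n')\geq i(n)$ for all $n'>n$. For such an $n$ we have $q_{i,n}=q_i$ whenever $i<i(n)$, so $p_n\geq\inf_iq_i$.
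\end{proof}

A finitely presented residually finite group has solvable word problem \cite[Chapter IV]{LS}. This gives the known half of Theorem \ref{theorem-A}.

\begin{proposition}[\cite{Gra14,LU}]\label{proposition-computable}
If $G$ is finitely presented and residually finite, every element of $\calC(G,\Q)$ is computable.
\end{proposition}

\begin{proof}
Let $\Delta$ and $K$ be as in \eqref{equation-infimum}, and let $\nu$ be the spectral measure of $\Delta$, of total mass $n$. Residually finite groups satisfy the determinant conjecture \cite[Theorem 13.3]{Luck}, that is, $\int_{(0,K]}\log\lambda\,d\nu\geq 0$. So $\nu((0,\lambda])\leq n\log K/\log(1/\lambda)$ for $0<\lambda<1$, and
$$0\leq\Tr\big((1-\Delta/K)^m\big)-b^{(2)}(\Delta)\leq\frac{n\log K}{\log(1/\lambda)}+n(1-\lambda/K)^m.$$
The traces are rational numbers which can be computed using the word problem.
\end{proof}

\subsection{Residually finite groups and algebras}

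Groups, $\F_2$-algebras and modules carry their profinite topologies, and \emph{closed} and \emph{open} always refer to these. Being residually finite means that the topology is Hausdorff. We shall use two known results.

\begin{enumerate}[(R1),leftmargin=1.2cm]
\item Every finitely generated subgroup of a finitely generated virtually free group is closed \cite{MHall}. This applies to amalgams and HNN extensions of finite groups.
\item Let $S$ be the free associative $\F_2$-algebra on a finite set and let $n\geq 4$. Then $\GL_n(S)$ is finitely presented \cite{KM}.
\end{enumerate}

In (R2), $\GL_n(S)$ coincides with the Steinberg group by \cite{Cohn,Sil}, and it is proved in \cite{KM} that the latter is finitely presented. Being graded, $S$ is residually finite. Hence so is $\GL_n(S)$, and one-sided inverses of square matrices over $S$ are two-sided.

\begin{definition}
A finitely generated group $H$ is \emph{effectively residually finite} if some algorithm lists homomorphisms from $H$ to finite groups such that each non-trivial element of $H$ survives under one of them. A homomorphism is given by the multiplication table of its target and the images of the generators.
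\end{definition}

Let $C$ be a subgroup of a group $A$. The \emph{double} of $A$ along $C$ is $D=A*_CA'$, where a prime denotes a second copy. Each finite quotient $\ol A$ of $A$ gives a virtually free quotient $\ol D=\ol A*_{\ol C}\ol A{}'$ of $D$. Bars denote images.

\begin{lemma}\label{lemma-double}
Let $A$ be residually finite, let $C\leq A$ be closed, and let $d\in D$.
\begin{enumerate}[i),leftmargin=1cm]
\item If $d\neq 1$, then $\ol d\neq 1$ for all sufficiently fine $\ol A$. In particular $D$ is residually finite.
\item Let $F\leq A$ and $L=\langle F,F'\rangle\leq D$. Then $L\cong F*_{F\cap C}F'$. If $F$ and $FC$ are closed in $A$ and $d\notin L$, then $\ol d\notin\ol L$ for all sufficiently fine $\ol A$.
\end{enumerate}
\end{lemma}

\begin{proof}
A reduced word in $D$ stays reduced in $\ol D$ once its syllables stay outside $\ol C$. This gives i). The description of $L$ follows from the normal form theorem, and the same description holds for $\ol L$.

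Now let $d\notin L$. We may assume that $d$ has minimal syllable length $k$ in $Ld$. If $k\leq 1$, say $d\in A\setminus F$, we take $\ol A$ with $\ol d\notin\ol F=\ol L\cap\ol A$. Otherwise $d=a_1\cdots a_k$ is reduced, say with $a_1\in A$, and $a_1\notin FC$ by minimality. Take $\ol A$ such that $\ol a_1\notin\ol F\,\ol C$ and $\ol a_i\notin\ol C$ for all $i$. An element of $\ol L$ of length $k$ has a reduced form with syllables in $\ol F\cup\ol F{}'$. So the first syllable of any reduced form of it lies in $\ol F\,\ol C$ or in $\ol F{}'\,\ol C$. Hence $\ol d\notin\ol L$.
\end{proof}

\section{Embeddings into finitely presented residually finite groups}\label{section-embedding}

\begin{theorem}\label{theorem-embedding}
For a finitely generated group $H$, the following are equivalent:
\begin{enumerate}[a),leftmargin=1cm]
\item $H$ embeds in a finitely presented residually finite group;
\item $H$ embeds as a closed subgroup in a finitely presented residually finite group;
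\item $H$ is recursively presented and effectively residually finite.
\end{enumerate}
\end{theorem}

Clearly b) implies a). The homomorphisms from a finitely presented group to finite groups can be listed, and so can its trivial words. Restricting to $H$ shows that a) implies c).

For the rest of this section we assume c). Write $H=F/N$ with $F$ free of finite rank, and fix a computable enumeration $r_1,r_2,\dots$ of $N$. Intersecting the kernels of the listed homomorphisms, we get finite-index normal subgroups of $F$,
$$N_1\supseteq N_2\supseteq\cdots,\qquad\bigcap_jN_j=N.$$
Schreier's method computes a finite generating set of $N_j$ from $j$. We put $Q_j=F/N_j$ and $\Lambda=\F_2F$. All modules in this section are right modules.

\subsection{A graded module attached to a counter machine}

A \emph{counter machine} has finitely many states and finitely many counters, each holding a non-negative integer. Each non-final state $q$ carries one instruction, of one of the following types:
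\begin{enumerate}[1),leftmargin=1cm]
\item add one to the counter $c$ and go to $q'$;
\item if $c$ is non-zero, subtract one from it and go to $q'$, and otherwise go to $q''$;
\item print a symbol $y$ and go to $q'$.
\end{enumerate}
Such machines can carry out any algorithm \cite{Min}. So there is a machine $\calE$ which, started with empty counters, runs forever and prints a sequence of \emph{blocks}. The $j$-th block is a finite list of words $u_{j,0},u_{j,1},\dots$ generating $N_j$, with $u_{j,0}=r_j$. Each word is followed by a comma and each block by a semicolon.

Let $j(k)$ be the number of blocks completed in the first $k$ steps, and let $k_0$ be the least $k$ with $j(k)=1$. For $k\geq k_0$ the function $j(k)$ is non-decreasing and takes every positive integer value, and block number $j(k)$ has at most $k$ words. Put $u(k,i)=u_{j(k),i}$ if this word exists, and $u(k,i)=1$ otherwise. Then
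\begin{equation}\label{equation-words}
u(k,0)=r_{j(k)},\qquad\langle u(k,0),\dots,u(k,k)\rangle=N_{j(k)}\qquad(k\geq k_0).
\end{equation}

The purpose of this delay is that $u(k,i)$ can be computed with small counters. There are a counter machine $\calM$, with initial state $q_{\rm in}$ and final state $q_{\rm out}$, and an integer $\kappa\geq 1$ with the following property. Start $\calM$ with $m$ and $i$ in two counters $c_1$ and $c_2$, the other counters being empty. Then $\calM$ prints $u(m+i,i)$ and stops with the counters as they were at the start, and the sum of the counters never exceeds $\kappa(m+i)$.

Indeed, let $k=m+i$. The machine simulates $k$ steps of $\calE$ in order to find $j(k)$. It then simulates them again, counting semicolons and commas and printing only the letters of the required word. Finally it clears its auxiliary counters. No counter ever has to exceed $k$.

We add three counters to those of $\calM$: two \emph{inputs} $a,b$ and a \emph{reservoir} $\varrho$. Define
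$$\calT=\bigotimes_c\F_2\langle c,\hat c\mid\hat c\,c=\hat c^2=0\rangle,\qquad\calB=\Lambda\otimes\calT,$$
where $c$ runs over all the counters. The algebra $\calT$ has a basis of \emph{monomials} $\prod_cc^{n_c}\hat c^{\varepsilon_c}$ with $n_c\geq 0$ and $\varepsilon_c\in\{0,1\}$. We call $\hat c$ the \emph{marker} of $c$. Give $a$ and $b$ degree $\kappa$, the other counters degree $1$, and the markers and $\Lambda$ degree $0$. There are finitely many monomials of each degree. Hence $\calB$ is a finitely presented residually finite algebra.

Let $V_1$ be the $\calB$-module generated by the states of $\calM$ and three new states $p_1,p_2,p_3$, all of degree $0$, with the following relations. Each instruction of $\calM$ contributes, according to its type,
$$1)\ \ q\varrho=q'c,\qquad 2)\ \ qc=q'\varrho\ \text{ and }\ q\hat c=q''\hat c,\qquad 3)\ \ qy=q'.$$
In addition we impose relations which unpack the inputs and pack them again:
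\begin{align*}
p_1a&=p_1c_1\varrho^{\kappa-1},&p_1\hat a&=p_2\hat a,\\
p_2b&=p_2c_2\varrho^{\kappa-1},&p_2\hat b&=q_{\rm in}\hat b,\\
q_{\rm out}c_1\varrho^{\kappa-1}&=q_{\rm out}a,&q_{\rm out}\hat c_1&=p_3\hat c_1,\\
p_3c_2\varrho^{\kappa-1}&=p_3b,&p_3\hat c_2&=p_1\hat c_2.
\end{align*}
All the relations are homogeneous.

A \emph{configuration} is a state multiplied by a monomial. Multiply one of the relations on the right by a monomial. Either both sides vanish, or we get a relation $wy=w'$ between two configurations, where $y$ is $1$ or a printed letter. In the second case we draw an edge from $w$ to $w'$ with label $y$. As a $\Lambda$-module, $V_1$ is generated by the vertices of this graph, with the edges as defining relations. So it is a direct sum with one summand for each connected component. The summand containing $w$ is the permutation module $\F_2[U\backslash F]$, where $U$ is the group of labels of the closed paths at $w$. We call $U$ the \emph{stabilizer} of $w$.

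Edges preserve the degree and the set of markers present, so the components are finite. Moreover, at most one edge leaves each vertex. Hence a component is either a tree with exactly one vertex that no edge leaves, or it contains exactly one cycle. Put
$$z=p_1\prod_{c\neq a,b}\hat c,\qquad z^\circ_{m,i}=z\,a^m\,b^i\hat b,\qquad z_{m,i}=z\,a^m\hat a\,b^i\hat b.$$

\begin{lemma}\label{lemma-components}
The configurations $z^\circ_{m,i}$ and $z_{m,i}$, for $m,i\geq 0$, lie in pairwise different components. The stabilizer of $z^\circ_{m,i}$ is trivial, and that of $z_{m,i}$ is $\langle u(m+i,i)\rangle$.
\end{lemma}

\begin{proof}
The path from $z^\circ_{m,i}$ unpacks $a$ and then stops, because the marker $\hat a$ is missing. So the component is a tree. At the last vertex of the path the counters $c_1$ and $b$ hold $m$ and $i$, so this vertex determines $(m,i)$.

The path from $z_{m,i}$ reaches the state $q_{\rm in}$ with $m$ in $c_1$, with $i$ in $c_2$, and with $(\kappa-1)(m+i)$ in the reservoir. It then follows the computation of $\calM$. By the choice of $\kappa$, the reservoir is never empty when an instruction of type 1) is due. At $q_{\rm out}$ the counters are as they were at $q_{\rm in}$, and the packing relations lead back to $z_{m,i}$. Thus $z_{m,i}$ lies on a cycle with label $u(m+i,i)$. It is the only vertex of this cycle with state $p_1$ and with $c_1$ empty, so the cycles are pairwise different.
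\end{proof}

Let $V_2$ be the quotient of $V_1$ by the homogeneous relation $za=zb$. This adds to the graph edges with trivial label from $z_{m+1,i}$ to $z_{m,i+1}$, edges with trivial label from $z^\circ_{m+1,i}$ to $z^\circ_{m,i+1}$, and some edges between configurations without the marker $\hat b$. For each $k$, the components of the $z_{k-i,i}$ are therefore joined along a path, and so are those of the $z^\circ_{k-i,i}$.

Put $V_0=V_1\oplus V_2$. Let $v$ and $x$ be the elements $z\hat b$ of the first and of the second summand, respectively, and write
$$v_k=va^k\hat a,\qquad x_k=xa^k\hat a.$$
Lemma \ref{lemma-components} and \eqref{equation-words} give the following.

\begin{proposition}\label{proposition-graded}
The graded $\calB$-module $V_0$ is finitely presented. As a $\Lambda$-module, each of its homogeneous parts is a finite direct sum of modules $\F_2[U\backslash F]$ with $U$ finitely generated. For $k\geq k_0$, four different summands in degree $\kappa k$ are generated by
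$$va^k,\qquad xa^k,\qquad v_k,\qquad x_k,$$
and the stabilizers of these elements are $1$, $1$, $\langle r_{j(k)}\rangle$ and $N_{j(k)}$, respectively. Both $v$ and $x$ are annihilated by $c$ and $\hat c$ for every counter $c\neq a$.\qed
\end{proposition}

\subsection{A vector with prescribed stabilizer}

We now add a single inhomogeneous relation.

\begin{proposition}\label{proposition-algebra}
There are a finitely presented residually finite $\F_2$-algebra $R$, a homomorphism $F\to R^\times$ and an element $e\in R$ such that:
\begin{enumerate}[i),leftmargin=1cm]
\item $ef=e$ for all $f\in N$;
\item for each $j$, there is a finite quotient of $R$ in which $\ol{ef}=\ol e$ implies $f\in N_j$;
\item the orbit $eF$ is closed in $R$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $V$ be the quotient of $V_0$ by the relation $(v+va+x)a^{k_0}=0$. This is a finitely presented $\calB$-module. We first establish the analogous statements for $V$ and $e=v_{k_0}$.

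\emph{The structure of $V$.} By the last assertion of Proposition \ref{proposition-graded}, the new relation amounts, over $\Lambda$, to
$$va^k=va^{k+1}+xa^k,\qquad v_k=v_{k+1}+x_k\qquad(k\geq k_0).$$
The first family only eliminates the free generators $xa^k$. So, as a $\Lambda$-module, $V=P\oplus E$. Here $P$ is the sum of the summands of $V_0$ other than $xa^k\Lambda$, $v_k\Lambda$ and $x_k\Lambda$ with $k\geq k_0$. The module $E$ has generators $v_k,x_k$ for $k\geq k_0$, and relations
$$v_kr_{j(k)}=v_k,\qquad x_kf=x_k\ \ (f\in N_{j(k)}),\qquad v_k=v_{k+1}+x_k.$$
Use the last relations to write $v_k=e+x_{k_0}+\cdots+x_{k-1}$. Every $x_l$ is fixed by $N$, so the relation $v_kr_{j(k)}=v_k$ becomes $er_{j(k)}=e$. The elements $r_{j(k)}$ exhaust $N$. Therefore
\begin{equation}\label{equation-E}
E=e\Lambda\oplus\bigoplus_{k\geq k_0}x_k\Lambda\cong\F_2H\oplus\bigoplus_{k\geq k_0}\F_2Q_{j(k)}.
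\end{equation}
This gives i).

For $n>k_0$, let $V^{(n)}$ be the image in $V$ of the part of $V_0$ of degree at least $\kappa n$. It is a $\calB$-submodule, and $V^{(n)}=P^{(n)}\oplus E^{(n)}$. Here $P^{(n)}$ is the part of $P$ of degree at least $\kappa n$, and $E^{(n)}$ is generated by the $v_k$ and $x_k$ with $k\geq n$. In the coordinates \eqref{equation-E}, the quotient map of $E$ by $E^{(n)}$ is
$$\theta_n\colon E\to\bigoplus_{k_0\leq k<n}\F_2Q_{j(k)},\qquad\theta_n\big(\xi,(\xi_k)_k\big)=(\ol\xi+\xi_k)_{k_0\leq k<n}.$$
We extend $\theta_n$ to $V$ by zero on $P$.

\emph{The topology of $V$.} Every $\Lambda$-submodule $U$ of finite index which contains some $V^{(n)}$ is open in the $\calB$-module $V$. Indeed, the set
$$\{w\in V\mid w\tau\in U\text{ for all monomials }\tau\}$$
is a $\calB$-submodule contained in $U$. It has finite index, because only the finitely many monomials of degree less than $\kappa n$ impose a condition. So the maps $\theta_n$ are continuous, and so are the $\Lambda$-linear maps from $P/P^{(n)}$ to finite modules, regarded as maps on $V$. By (R1), the latter separate the points of $P$.

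Suppose that $(\xi,(\xi_k))\in E$ is killed by every $\theta_n$. For large $k$ we have $\xi_k=0$, and the support of $\xi$ injects into $Q_{j(k)}$. Hence $\xi=0$, and then all the $\xi_k$ vanish. So $V$ is residually finite. The stabilizer of $\theta_n(e)=(1,\dots,1)$ in $F$ is $N_{j(n-1)}$, which gives ii).

Let $w$ be in the closure of $eF$. Its component in $P$ is zero, so $w=(\xi,(\xi_k))\in E$. Take $n$ so large that $\xi_k=0$ for $k\geq n-1$ and the support of $\xi$ injects into $Q_{j(n-1)}$. There is $f\in F$ with $\theta_n(w)=\theta_n(ef)$, that is, with $\ol\xi+\xi_k=\ol f$ for $k_0\leq k<n$. The equation for $k=n-1$ shows that $\xi$ is a single element of $H$, congruent to $f$ modulo $N_{j(n-1)}$. As the $N_j$ are nested, the other equations give $\xi_k=0$. So $w\in eF$, and iii) holds in $V$.

\emph{The algebra.} Let $\epsilon\colon\calB\to\F_2$ send $F$ to $1$, and all counters and markers to $0$. Put $R=\calB\oplus V$, with product
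$$(\beta,w)(\beta',w')=(\beta\beta',\,w\beta'+\epsilon(\beta)w').$$
This algebra is finitely presented. Take the generators and relations of $\calB$ and of $V$, and add $\ell q=\epsilon(\ell)q$ and $qq'=0$ for all generators $\ell$ of $\calB$ and $q,q'$ of $V$.

Let $U$ be an open submodule of $V$. Then $I\oplus U$ is an ideal of finite index in $R$ for every sufficiently small open ideal $I$ of $\calB$; it is enough that $\epsilon(I)=0$ and $VI\subseteq U$. Hence $R$ is residually finite, $V$ is closed in $R$, and the topology induced on $V$ is its profinite topology. So i)--iii) pass from $V$ to $R$.
\end{proof}

\subsection{From algebras to groups}

\begin{proposition}\label{proposition-benign}
There are a finitely presented residually finite group $A$ containing $F$, and a finitely generated subgroup $C\leq A$, such that:
\begin{enumerate}[i),leftmargin=1cm]
\item $F\cap C=N$;
\item for each $j$, there is a finite quotient of $A$ in which $f\in F$ and $\ol f\in\ol C$ imply $f\in N_j$;
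\item $F$, $C$ and $FC$ are closed in $A$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $R$ and $e$ from Proposition \ref{proposition-algebra}. Write $R=S/\gotJ$, where $S$ is a free algebra of finite rank and $\gotJ$ is a finitely generated ideal. Since $R$ is residually finite, $\gotJ$ is closed. Consider the closed subgroups
$$\Omega=\left\{\begin{pmatrix}g&m\\0&h\end{pmatrix}\ \middle|\ g,h\in\GL_4(S),\ m\in M_4(S)\right\},\qquad C_0=\{\omega\in\Omega\mid m\in M_4(\gotJ)\}$$
of $\GL_8(S)$. The additive span of $\GL_4(S)$ is $M_4(S)$. So $M_4(\gotJ)$ is spanned by the matrices $g(\rho E_{11})h$, where $g,h\in\GL_4(S)$ and $\rho$ runs over a finite generating set of $\gotJ$. By (R2), the group $C_0$ is finitely generated.

The map
$$\sigma\colon\Omega\to M_4(R),\qquad\sigma(\omega)=g^{-1}m\bmod\gotJ,$$
is continuous. Its fibers are the cosets $C_0\omega$, because the upper right block of $\omega'\omega^{-1}$ is $g'(g'^{-1}m'-g^{-1}m)h^{-1}$.

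For each free generator $y$ of $F$, the matrix $\operatorname{diag}(y,y^{-1},1,1)$ over $R$ is a product of elementary matrices, by Whitehead's lemma. It therefore lifts to some $h_y\in\GL_4(S)$. Extend this choice to a homomorphism $f\mapsto h_f$ on $F$. Modulo $\gotJ$, the first row of $h_f$ is $(f,0,0,0)$. Choose a lift $\wt e\in S$ of $e$, and put
$$\iota(f)=\begin{pmatrix}1&0\\0&h_f\end{pmatrix},\qquad w=\begin{pmatrix}1&\wt eE_{11}\\0&1\end{pmatrix}.$$
Then $\sigma(w\iota(f))=(ef)E_{11}$. Thus $C_0w\iota(F)=\sigma^{-1}(eF\,E_{11})$, and this set is closed.

Now let $A=\GL_8(S)\times F$ and $C=w^{-1}C_0w\times F$, and embed $F$ in $A$ by $f\mapsto(\iota(f),f)$. By (R2), the group $A$ is finitely presented and residually finite. The subgroup $F$ is closed, being the graph of a homomorphism. The sets $C$ and $CF=w^{-1}C_0w\iota(F)\times F$ are closed, and so is $FC=(CF)^{-1}$. This proves iii).

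Modulo $\gotJ$, the upper right block of $w\iota(f)w^{-1}$ is $(ef-e)E_{11}$. So $N\subseteq C$. The same formula gives ii), by mapping $A$ to $\GL_8(\ol R)$, where $\ol R$ is the finite quotient in Proposition \ref{proposition-algebra} ii). Finally, ii) implies $F\cap C\subseteq\bigcap_jN_j=N$.
\end{proof}

\subsection{The rope trick}

\begin{proof}[Proof of Theorem \ref{theorem-embedding}]
We show that c) implies b). Let $A$ and $C$ be as in Proposition \ref{proposition-benign}. The double $D=A*_CA'$ is finitely presented, and it contains $L=\langle F,F'\rangle\cong F*_NF'$. Let $\phi\colon L\to H$ be the quotient map on $F$ and the trivial map on $F'$. Following Higman, define the HNN extension
$$G=\big\langle D\times H,\ t\ \big|\ t^{-1}(l,1)t=(l,\phi(l))\text{ for }l\in L\big\rangle.$$
It contains $H$.

\emph{$G$ is finitely presented.} Let $y_i$, $y_i'$ and $\eta_i$ be the corresponding generators of $F$, $F'$ and $H$. The group $G$ is defined by the relations of $D$, the relations saying that the $\eta_i$ commute with the generators of $D$, the relations
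$$t^{-1}y_it=y_i\eta_i,\qquad t^{-1}y_i't=y_i',$$
and the relations $r(\eta)=1$ for $r\in N$. The last family follows from the others. Indeed, $r(y)=r(y')$ in $D$, so
$$r(y)r(\eta)=t^{-1}r(y)t=t^{-1}r(y')t=r(y')=r(y).$$

\emph{Virtually free quotients of $G$.} Fix $j$. Let $\ol A$ be any finite quotient of $A$ at least as fine as the one in Proposition \ref{proposition-benign} ii). The map $F\to Q_j$ factors through $\ol F$ and kills $\ol F\cap\ol C$. Since $\ol L\cong\ol F*_{\ol F\cap\ol C}\ol F{}'$, the map $\phi$ induces a homomorphism $\ol\phi\colon\ol L\to Q_j$.

The subgroups $\ol L$ and $\ker\ol\phi$ of $\ol D$ are finitely generated, so they are closed by (R1). Let $\wh D$ be a finite quotient of $\ol D$ which separates $\ker\ol\phi$ from its finitely many other cosets in $\ol L$. Then $\ol\phi$ induces a homomorphism $\wh\phi$ from the image $\wh L$ of $\ol L$ to $Q_j$. We obtain a homomorphism from $G$ to the virtually free group
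$$\wh G=\big\langle\wh D\times Q_j,\ t\ \big|\ t^{-1}(l,1)t=(l,\wh\phi(l))\text{ for }l\in\wh L\big\rangle.$$

\emph{$G$ is residually finite and $H$ is closed.} A non-trivial element of $H$ survives in $\wh G$ when $j$ is large. The image of $H$ in $\wh G$ is the finite subgroup $Q_j$, which is closed. So it suffices to show that each $g\in G\setminus H$ is mapped outside $Q_j$ for suitable choices.

If $g=(d,h)\in D\times H$, then $d\neq 1$, and we apply Lemma \ref{lemma-double} i). Otherwise $g$ has a reduced form involving $t$. That this form is reduced is expressed by finitely many conditions of the form $(d,h)\notin L\times 1$ or $(d,h)\notin\{(l,\phi(l))\mid l\in L\}$. Each of them holds for one of the following reasons:
$$h\neq 1,\qquad\text{or}\qquad d\in L\text{ and }h\neq\phi(d),\qquad\text{or}\qquad d\notin L.$$
Choose $j$ so that the inequalities of the first two kinds persist in $Q_j$. By Lemma \ref{lemma-double} ii), we can then choose $\ol A$ so that $\ol d\notin\ol L$ in the conditions of the third kind. Finally choose $\wh D$ so that these elements stay outside $\wh L$. The image of $g$ in $\wh G$ is now in reduced form. By Britton's lemma it does not belong to $\wh D\times Q_j$.
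\end{proof}

\section{The lamplighter group and closed manifolds}\label{section-lamplighter}

\subsection{A family of extensions of Coxeter groups}\label{subsection-coxeter}

Let $Z$ be a countable group, and let $(h_k)$ be a family of elements of $Z$ such that
\begin{equation}\label{equation-sparse}
\text{the }h_k^{\pm1}\text{ are pairwise distinct, and no product of three of them is trivial.}
\end{equation}
Given $m_k\in\{2,4,6,\dots\}\cup\{\infty\}$, define
\begin{equation}\label{equation-Pi}
\Pi=\big\langle Z,\ s\ \big|\ s^2=1,\ (s\,h_ksh_k^{-1})^{m_k}=1\text{ whenever }m_k<\infty\big\rangle.
\end{equation}
Then $\Pi=\calW\rtimes Z$, where $\calW$ is the Coxeter group with generators $s_h=hsh^{-1}$ for $h\in Z$. The pair $\{s_h,s_{hh_k}\}$ has label $m_k$, and all other pairs have label $\infty$. By \eqref{equation-sparse}, no three generators have pairwise finite labels. Recall that a subset of the generators of a Coxeter group generates the Coxeter group with the induced labels, and that finitely generated Coxeter groups are linear \cite{Davis}.

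Our main example has $Z=\Z^2$ and, for $k\geq 1$,
$$h_k=(3^j,\,k-3^j),\qquad\text{where }3^j\leq k<3^{j+1}.$$
The first coordinates are odd and positive, so \eqref{equation-sparse} holds. We denote the resulting group by $\Pi(m)$, where $m=(m_k)_{k\geq1}$. Similar sparse sets, closed in the profinite topology, appear in \cite{Dys,Rau}.

\begin{lemma}\label{lemma-effective}
If the sequence $m$ is computable, then $\Pi(m)$ is recursively presented and effectively residually finite.
\end{lemma}

\begin{proof}
The presentation \eqref{equation-Pi} is recursive. For $n\geq 1$ let $Z_n=(\Z/2\cdot3^n\Z)^2$. Let $\calW_n$ be the Coxeter group with generators indexed by $Z_n$, in which the label of a pair depends on its difference $\delta$ as follows. It is $m_k$ if $\delta\equiv\pm h_k$ with $k<3^n$. It is $2$ if the first coordinate of $\delta$ is congruent to $3^n$. It is $\infty$ in all other cases.

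For $k\geq3^n$, the first coordinate of $\pm h_k$ is congruent to $3^n$, and $m_k$ is even or infinite. So there is a natural homomorphism $\Pi(m)\to\calW_n\rtimes Z_n$. For large $n$, any given finite subset of $\Z^2$ is mapped injectively to $Z_n$, with its labels preserved. Hence every non-trivial element of $\Pi(m)$ survives in some $\calW_n\rtimes Z_n$. These groups are residually finite, and finite presentations of them can be computed from $n$. It remains to list all their homomorphisms to finite groups.
\end{proof}

\subsection{A computation of \texorpdfstring{$\ell^2$}{l2}-Betti numbers}

We use the description of the lamplighter group algebra in \cite[Section 4]{AC}. Let $X=\{0,1\}^{\Z}$, with the uniform product measure $\mu$ and the shift $T(x)_i=x_{i+1}$. The Fourier transform identifies $\Q\Gamma$ with the crossed product generated by a unitary $t$ and the characteristic functions $\chi_U$ of the clopen sets. We have $t\chi_Ut^{-1}=\chi_{T(U)}$, and the trace of $\chi_U$ is $\mu(U)$. In the notation for a cylinder set, the underlined symbol is in position $0$.

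\begin{proposition}\label{proposition-matrix}
Let $I\subseteq\{1,2,\dots\}$. Put $m_k=2$ for $k\in I$ and $m_k=\infty$ for $k\notin I$. Then there is a matrix $B$ over $\Q[\Gamma\times\Pi(m)]$ with
$$b^{(2)}(B)=\frac18\sum_{k\in I}\frac1{2^k}.$$
\end{proposition}

\begin{proof}
Let $E=[1\ul0]$. The set on which the first return to $E$ reads the word $0^a1^b$ is
$$W=[1\ul0\,0^{a-1}1^b0]\quad(a,b\geq1),\qquad\text{with}\quad|W|=a+b,\quad\mu(W)=2^{-a-b-2}.$$
The sets $T^p(W)$ with $0\leq p<|W|$ partition $X$ up to a null set. The bottom levels of these towers fill $E$, and the top levels fill $T^{-1}(E)$.

Let $g_0=(1,0)$ and $g_1=(0,1)$ be the generators of $\Z^2\leq\Pi(m)$, and put
$$Y=\chi_{X\setminus E}\,t\,(\chi_{[\ul0]}g_0+\chi_{[\ul1]}g_1).$$
On $\ell^2(\Gamma\times\Pi(m))$, this operator maps each level of a tower unitarily onto the next one, and it kills the top level. Let $B$ be the $8\times4$ matrix of the following system of equations in $\xi_1,\dots,\xi_4$:
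\begin{gather*}
(\chi_{X\setminus E}-Y)\xi_i=0\qquad(1\leq i\leq4),\\
\chi_E(\xi_2-s\xi_1)=\chi_E(\xi_4-s\xi_3)=0,\qquad
\chi_{T^{-1}(E)}(\xi_3-s\xi_1)=\chi_{T^{-1}(E)}(\xi_4-s\xi_2)=0.
\end{gather*}
The entries of $B$ commute with the projection onto each tower. So $\ker B$ is the orthogonal sum of the solution spaces on the individual towers.

Consider the tower over $W$. The first line says that $\xi_i$ is determined by its bottom component $\zeta_i=\chi_W\xi_i$. Its top component is then $t^{|W|-1}h\zeta_i$, where $h=g_0^ag_1^{b-1}=(a,b-1)$. With $s'=h^{-1}sh$, the second line becomes
$$\zeta_2=s\zeta_1,\qquad\zeta_4=s\zeta_3,\qquad\zeta_3=s'\zeta_1,\qquad\zeta_4=s'\zeta_2.$$
So the solution space is isomorphic to the kernel of $ss'-s's$ on the range of $\chi_W$.

If $h=h_k$ with $k\in I$, then $s$ and $s'$ commute, and this kernel has dimension $\mu(W)$. In all other cases $(ss')^2$ has infinite order, so it fixes no non-zero $\ell^2$-vector and the kernel is zero. For each $k$ there is exactly one $W$ with $h=h_k$. It satisfies $a+b-1=k$, so $\mu(W)=2^{-k-3}$. Summing over $W$ gives the formula.
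\end{proof}

\subsection{Characterizing the \texorpdfstring{$\ell^2$}{l2}-Betti numbers of closed manifolds}

\begin{theorem}\label{theorem-manifolds}
The union of the sets $\calC(G,\Q)$, over all finitely presented residually finite groups $G$, is the set of non-negative computable real numbers. Consequently, Theorem \ref{theorem-A} holds.
\end{theorem}

\begin{proof}
One inclusion is Proposition \ref{proposition-computable}. Conversely, let $r\geq0$ be computable. Choose an integer $n>8r$, and write $8r/n=\sum_{k\in I}2^{-k}$ with $I$ a computable set. Let $m$ be as in Proposition \ref{proposition-matrix}. The direct sum of $n$ copies of $B$ shows that $r\in\calC(\Gamma\times\Pi(m),\Q)$.

The group $\Gamma$ is recursively presented, and the quotients $\Z_2\wr\Z_l$ show that it is effectively residually finite. By Lemma \ref{lemma-effective}, the product $\Gamma\times\Pi(m)$ has the same two properties. By Theorem \ref{theorem-embedding}, it embeds in a finitely presented residually finite group $G$, and $r\in\calC(G,\Q)$.

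This proves that a) and b) of Theorem \ref{theorem-A} are equivalent. Lemma \ref{lemma-manifold} shows that b) and c) are equivalent, and gives the final assertion. The equivalence of c) and d) is L\"uck's approximation theorem \cite{Luck94}.
\end{proof}

\begin{remark}
No single group accounts for all these numbers. For a fixed $G$, the proof of Proposition \ref{proposition-computable} is uniform in the matrix, so a diagonal argument produces a positive computable number outside $\calC(G,\Q)$.
\end{remark}

\section{The second \texorpdfstring{$\ell^2$}{l2}-Betti number of a finitely presented group}\label{section-groups}

\subsection{The first \texorpdfstring{$\ell^2$}{l2}-Betti number of \texorpdfstring{$\Pi$}{Pi}}

We return to the general group \eqref{equation-Pi}, with the convention $1/\infty=0$.

\begin{proposition}\label{proposition-first}
Suppose that $Z$ is infinite and amenable, and that $\sum_k1/(2m_k)\leq1/8$. Then
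$$b_1^{(2)}(\Pi)=\frac12-\sum_k\frac1{2m_k}.$$
\end{proposition}

\begin{proof}
We discard the indices with $m_k=\infty$. The Davis complex of $\calW$ is contractible \cite{Davis}, and by \eqref{equation-sparse} it has dimension at most two. Its vertices are the elements of $\calW$. Its edges are the cosets of the groups $\langle s_h\rangle$, and we say that these edges have \emph{type} $h$. Its faces are the cosets of the dihedral groups $\langle s_h,s_{hh_k}\rangle$. Such a face has $m_k$ edges of type $h$ and $m_k$ edges of type $hh_k$.

The group $\Pi$ acts on this complex. There is one orbit of vertices, with stabilizer $Z$, and one orbit of edges, with stabilizer $\langle s\rangle$. For each $k$ there is one orbit of faces, with stabilizer of order $2m_k$. So the cellular chain complex is an exact sequence
$$0\to\bigoplus_kP_k\xrightarrow{\ \partial\ }P\to\C[\Pi/Z]\to\C\to0,$$
where $P$ and $P_k$ are projective $\C\Pi$-modules of von Neumann dimensions $1/2$ and $1/(2m_k)$. All the $\ell^2$-Betti numbers of $Z$ vanish, so the modules $\Tor_p(\calN(\Pi),\C[\Pi/Z])$ have dimension zero. Hence $b_1^{(2)}(\Pi)$ is the dimension of the cokernel of $\calN(\Pi)\otimes\partial$. It suffices to show that this map is injective.

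Let $f$ be an $\ell^2$-cycle supported on the faces whose index $k$ lies in a finite set $K$, and consider only those faces. We show that $f(\varphi_0)=0$ for each face $\varphi_0$. After a translation, $\varphi_0$ contains the edge $\langle s\rangle$.

Form the incidence graph between the edges of type $1$ and the faces containing them. By \eqref{equation-sparse}, the group generated by $s$ and the elements $s_{h_k^{\pm1}}$ with $k\in K$ is the free product of the corresponding dihedral groups, amalgamated over $\langle s\rangle$. The component of $\varphi_0$ in the incidence graph is its Bass--Serre tree. We root this tree at $\varphi_0$.

For a face $\varphi$ with index $k$, write $n_\varphi=m_k-1$. Then $\varphi$ has at least $n_\varphi$ edges as children. Each edge lies in two faces of each index, and
$$2\sum_{k\in K}\frac1{m_k-1}\leq4\sum_{k\in K}\frac1{m_k}\leq1.$$
Let $\varepsilon$ be a child of $\varphi$, and let $\psi$ run over the children of $\varepsilon$. The cycle condition at $\varepsilon$ and the Cauchy--Schwarz inequality give
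$$|f(\varphi)|^2\leq\Big(\sum_\psi|f(\psi)|\Big)^2\leq\sum_\psi n_\psi|f(\psi)|^2.$$
Let $M_d$ be the sum of $n_\varphi|f(\varphi)|^2$ over the faces in the $d$-th generation. Summing the last inequality over $\varphi$ and $\varepsilon$, we get $M_d\leq M_{d+1}$. But $\sum_dM_d<\infty$, because $K$ is finite and $f$ is square-summable. So $M_0=0$, as required.
\end{proof}

\subsection{Characterizing the values of \texorpdfstring{$b_2^{(2)}$}{b2}}

\begin{lemma}\label{lemma-tiles}
Let $y>0$ be such that $-y$ is limsup-computable. Then there are a computable sequence $(m_k)_{k\geq1}$ in $\{2,4,8,\dots\}\cup\{\infty\}$ and a recursively enumerable set $I$ with
$$y=\sum_{k\notin I}\frac1{2m_k}.$$
If $-y$ is upper semicomputable, one can take $I=\emptyset$.
\end{lemma}

\begin{proof}
Write $y=\liminf_nq_n$, where $(q_n)_{n\geq2}$ is a computable sequence of rationals, non-decreasing in the second case. After rounding down, we may assume that $0\leq q_n\in2^{-n}\Z$.

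At stage $n$ we construct a tiling of $[0,q_n)$ by half-open dyadic intervals. We discard those tiles of the previous stage which are not contained in $[0,q_n)$. The remaining ones tile an initial segment, and we complete the tiling with new tiles of length $2^{-n}$.

Enumerate the dyadic intervals of length at most $1/4$ as $J_1,J_2,\dots$. If $J_k$ has length $2^{-n}$ and is introduced at stage $n$, put $m_k=2^{n-1}$. Otherwise put $m_k=\infty$. Let $I$ be the set of indices of the tiles that are discarded at some stage. It is empty if $(q_n)$ is non-decreasing.

The sum in the statement is the total length of the tiles which are never discarded. These are disjoint and contained in $[0,y)$. Let $0\leq p<y$, and choose $n_0$ with $q_n>p+2^{-n_0}$ for all $n\geq n_0$. Either the tile containing $p$ at stage $n_0$ is never discarded, or it is replaced by one of length at most $2^{-n_0}$, which is never discarded. So these tiles cover $[0,y)$.
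\end{proof}

\begin{theorem}\label{theorem-groups}
The second $\ell^2$-Betti numbers of finitely presented groups are exactly the non-negative limsup-computable numbers. Those of finitely presented residually finite groups are exactly the non-negative upper semicomputable numbers.
\end{theorem}

\begin{proof}
\emph{Necessity.} Let $G$ be finitely presented, and let $\partial_2$ be the second boundary matrix of the universal cover of a presentation complex. The kernel of $\partial_2$ over $\Z G$ is recursively enumerable. Let $\partial_{3,j}$ be the matrix formed by the first $j$ vectors in an enumeration, and put $\Delta_j=\partial_2^*\partial_2+\partial_{3,j}\partial_{3,j}^*$. An integer bound $K_j\geq2$ for $\|\Delta_j\|$ can be read off from the coefficients. By the continuity of the dimension and \eqref{equation-infimum},
$$b_2^{(2)}(G)=\inf_jb^{(2)}(\Delta_j)=\inf_{j,m}\Tr\big((1-\Delta_j/K_j)^m\big).$$

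If $G$ is residually finite, these traces are computable, so $b_2^{(2)}(G)$ is upper semicomputable. In general, each trace depends only on which words in a finite list are trivial in $G$. Using just the trivial words found in the first $n$ steps of an enumeration, we get a computable approximation which is correct for large $n$. Replace negative approximations by $0$ and apply Lemma \ref{lemma-limsup}.

\emph{Sufficiency.} The value $0$ is attained by the trivial group. Taking the direct product with a group of order $l$ divides $b_2^{(2)}$ by $l$, and taking the free product of $n$ copies multiplies it by $n$. Both operations preserve finite presentability and residual finiteness. So we may assume that the given number $r$ lies in $(3/8,1/2)$. Let $(m_k)$ and $I$ be given by Lemma \ref{lemma-tiles} for $y=1/2-r$. We first find a finitely generated subgroup $\Pi$ of a finitely presented group $A$ with $b_1^{(2)}(\Pi)=r$.

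Suppose that $r$ is upper semicomputable, so that $I=\emptyset$. Take $\Pi=\Pi(m)$. Proposition \ref{proposition-first} gives $b_1^{(2)}(\Pi)=r$. By Lemma \ref{lemma-effective} and Theorem \ref{theorem-embedding}, the group $\Pi$ is a closed subgroup of a finitely presented residually finite group $A$.

In the general case we use P.~Hall's group \cite{PHall},
$$Z_0=\big\langle\alpha,\tau\ \big|\ h_k:=[\alpha,\tau^{-k}\alpha\tau^k]\text{ is central for all }k\geq1\big\rangle.$$
It is solvable, and its center is free abelian on the $h_k$. The quotient $Z=Z_0/\langle h_k\mid k\in I\rangle$ is infinite, solvable and recursively presented. Define $\Pi$ by the presentation \eqref{equation-Pi}, with $k$ running over \emph{all} positive integers. This is a finitely generated, recursively presented group, so it embeds in a finitely presented group $A$ by Higman's theorem \cite{Hig}. For $k\in I$ we have $h_k=1$, and the $k$-th relation follows from $s^2=1$. The family $(h_k)_{k\notin I}$ satisfies \eqref{equation-sparse}. So Proposition \ref{proposition-first} again gives $b_1^{(2)}(\Pi)=r$.

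In both cases, let $G$ be the double of $A\times\Z$ along $\Pi$. It is finitely presented, and in the first case it is residually finite by Lemma \ref{lemma-double} i). All the $\ell^2$-Betti numbers of $A\times\Z$ vanish. The Mayer--Vietoris sequence with coefficients in $\calN(G)$ therefore gives $b_2^{(2)}(G)=b_1^{(2)}(\Pi)=r$.
\end{proof}

\begin{remark}
We have not determined the $\ell^2$-Betti numbers of closed manifolds with \emph{arbitrary} fundamental group. By \eqref{equation-infimum} and Lemma \ref{lemma-limsup}, they are limsup-computable. The sharper conclusion of Proposition \ref{proposition-computable} uses both the word problem and the determinant conjecture, and a counterexample to the latter for general groups has recently been announced \cite{OAI}.
\end{remark}

Our methods also leave degree one untouched. By Poincar\'e duality, the following is equivalent to Atiyah's original question for closed $4$-manifolds.

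\begin{question}
Can the first $\ell^2$-Betti number of a finitely presented group be irrational?
\end{question}

\begin{thebibliography}{99}

\bibitem{AC} P. Ara, J. Claramunt, \emph{$L^2$-Betti numbers arising from the lamplighter group}, arXiv:2005.12814.

\bibitem{Ati} M. F. Atiyah, \emph{Elliptic operators, discrete groups and von Neumann algebras}, Ast\'erisque {\bf 32--33} (1976), 43--72.

\bibitem{Aus} T. Austin, \emph{Rational group ring elements with kernels having irrational dimension}, Proc. London Math. Soc. {\bf 107} (2013), 1424--1448.

\bibitem{Cohn} P. M. Cohn, \emph{On the structure of the $GL_2$ of a ring}, Publ. Math. Inst. Hautes \'Etudes Sci. {\bf 30} (1966), 5--53.

\bibitem{Davis} M. W. Davis, \emph{The Geometry and Topology of Coxeter Groups}. Princeton University Press, 2008.

\bibitem{DiSc} W. Dicks, T. Schick, \emph{The spectral measure of certain elements of the complex group ring of a wreath product}, Geom. Dedicata {\bf 93} (2002), 121--137.

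\bibitem{Dys} V. H. Dyson, \emph{A family of groups with nice word problems}, J. Austral. Math. Soc. {\bf 17} (1974), 414--425.

\bibitem{FFS} F. Fournier-Facio, B. Sun, preprint on groups with prescribed $L^2$-Betti numbers, 2025.

\bibitem{Gra14} \L. Grabowski, \emph{On Turing dynamical systems and the Atiyah problem}, Invent. Math. {\bf 198} (2014), 27--69.

\bibitem{Gra16} \L. Grabowski, \emph{Irrational $l^2$-invariants arising from the lamplighter group}, Groups Geom. Dyn. {\bf 10} (2016), 795--817.

\bibitem{GZ} R. I. Grigorchuk, A. \.Zuk, \emph{The lamplighter group as a group generated by a $2$-state automaton, and its spectrum}, Geom. Dedicata {\bf 87} (2001), 209--244.

\bibitem{MHall} M. Hall, \emph{Coset representations in free groups}, Trans. Amer. Math. Soc. {\bf 67} (1949), 421--432.

\bibitem{PHall} P. Hall, \emph{Finiteness conditions for soluble groups}, Proc. London Math. Soc. {\bf 4} (1954), 419--436.

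\bibitem{Hig} G. Higman, \emph{Subgroups of finitely presented groups}, Proc. Roy. Soc. London Ser. A {\bf 262} (1961), 455--475.

\bibitem{KMS} O. Kharlampovich, A. Myasnikov, M. Sapir, \emph{Algorithmically complex residually finite groups}, Bull. Math. Sci. {\bf 7} (2017), 309--352.

\bibitem{KM} S. Krsti\'c, J. McCool, \emph{Presenting $GL_n(k\langle T\rangle)$}, J. Pure Appl. Algebra {\bf 141} (1999), 175--183.

\bibitem{LU} C. L\"oh, M. Uschold, \emph{$L^2$-Betti numbers and computability of reals}, Computability {\bf 12} (2023), 175--201.

\bibitem{Luck94} W. L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. {\bf 4} (1994), 455--481.

\bibitem{Luck} W. L\"uck, \emph{$L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory}. Springer-Verlag, Berlin, 2002.

\bibitem{LS} R. C. Lyndon, P. E. Schupp, \emph{Combinatorial Group Theory}. Springer-Verlag, Berlin, 1977.

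\bibitem{Min} M. L. Minsky, \emph{Computation: Finite and Infinite Machines}. Prentice-Hall, 1967.

\bibitem{OAI} OpenAI, \emph{A counterexample to the group-ring determinant conjecture}, preprint, 2026, github.com/openai/math.

\bibitem{OT} D. Osin, A. Thom, \emph{Normal generation and $\ell^2$-Betti numbers of groups}, Math. Ann. {\bf 355} (2013), 1331--1347.

\bibitem{PSZ} M. Pichot, T. Schick, A. \.Zuk, \emph{Closed manifolds with transcendental $L^2$-Betti numbers}, J. London Math. Soc. {\bf 92} (2015), 371--392.

\bibitem{Rau} E. Rauzy, \emph{Obstruction to a Higman embedding theorem for residually finite groups with solvable word problem}, J. Group Theory {\bf 24} (2021), 445--452.

\bibitem{Sil} J. R. Silvester, \emph{On the $K_2$ of a free associative algebra}, Proc. London Math. Soc. {\bf 26} (1973), 35--56.

\bibitem{ZW} X. Zheng, K. Weihrauch, \emph{The arithmetical hierarchy of real numbers}, Math. Log. Q. {\bf 47} (2001), 51--65.

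\end{thebibliography}
\end{document}
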